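\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathbb B}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Packings of congruent ellipsoids and $\ell_p$-balls]{Densest packings of congruent ellipsoids and weighted $\ell_p$-balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
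For $1<p<\infty$, let $\Delta_p(n)$ be the supremum of the densities of packings of $\R^n$ by congruent copies of a weighted $\ell_p$-ball, taken over all packings and all weights. We prove that
\[
c_p\,n^{-1/p}\le \Delta_p(n)\le C_p\,(\log n)^{3/2}\,n^{-1/p}.
\]
In particular, the highest density attainable by congruent ellipsoids is $n^{-1/2+o(1)}$, although for Euclidean balls it is exponentially small. We also bound the packing densities of all ellipsoids, in all dimensions $n\ge2$, by one constant smaller than $1$.

For equal weights the behavior is different. We show that congruent copies of the standard $\ell_p$-ball, rotated arbitrarily, cannot be packed with density exceeding $Ce^{-cn/p}$, where $c$ and $C$ are absolute constants.

One ingredient of the asymptotic upper bounds is the reduction of integrals over weighted $\ell_p$-balls to products of one-dimensional integrals, which Kabluchko, Marynych and Prochno used to compute intrinsic volumes.
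\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How densely space can be filled with copies of a given solid is one of the oldest questions of geometry. Upper bounds are particularly scarce when the copies may be rotated, because neighboring bodies then have no norm in common. In this paper we study this question for ellipsoids and, more generally, for the weighted $\ell_p$-balls
\[
\B_p^n(a):=\Bigl\{x\in\R^n:\ \sum_{k=1}^n|a_kx_k|^p\le1\Bigr\},\qquad a\in(0,\infty)^n.
\]
We write $\B_p^n$ if all weights are $1$, and $|\cdot|$ for the Euclidean norm.

Let $K\subset\R^n$ be a convex body. A \emph{packing} is a family of isometric images $K_i=g_iK$ with disjoint interiors. If $\mathcal N_R$ of them lie in $R\B_2^n$, the density of the packing is
\[
\limsup_{R\to\infty}\frac{\mathcal N_R\Vol_n(K)}{\Vol_n(R\B_2^n)}.
\]
Let $\delta(K)$ be the supremum of these densities, and put
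\[
\Delta_p(n):=\sup_{a\in(0,\infty)^n}\delta\bigl(\B_p^n(a)\bigr).
\]
Thus, $\Delta_2(n)$ is the supremum of the packing densities of all $n$-dimensional ellipsoids.

For the ball, Blichfeldt~\cite{Bl} proved $\delta(\B_2^n)\le\frac{n+2}2\,2^{-n/2}$, an estimate that has since been improved exponentially~\cite{KL}. In the plane, all ellipses have packing density $\pi/\sqrt{12}$ by a theorem of L.~Fejes T\'oth~\cite{FT}. Bezdek and Kuperberg~\cite{BK} discovered that from dimension three on, ellipsoids can do better than in any lattice packing. They filled the channels of a lattice packing of balls with needles, and then made balls and needles congruent by an affine map. Denser examples are due to Wills~\cite{Wi} and Sch\"urmann~\cite{Sch}, and Donev et al.~\cite{DSCT} reached $0.7707$ in $\R^3$. These examples leave open how large $\Delta_2(n)$ is. To our knowledge, it was not known whether $\Delta_2(3)<1$, whether $\Delta_2(n)\to0$, or whether $\Delta_2(n)$ is exponentially small. We show that the answers are yes, yes and no.

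For packings of $\B_p^n$ by \emph{translates}, $p\ge2$, van der Corput and Schaake~\cite{CS} obtained the bound $2^{-n/p+o(n)}$, which was improved by Sah, Sawhney, Stoner and Zhao~\cite{SSSZ}. If rotations are allowed, the available methods require a large inscribed ball; see G.~Fejes T\'oth and Kuperberg~\cite{FK}, and~\cite{FFV} for the crosspolytope. They cover $1\le p\le2$. For $p>2$, we are not aware of an earlier proof that $\delta(\B_p^n)\to0$.

Our asymptotic upper bounds share an ingredient with the work of Kabluchko, Marynych and Prochno~\cite[Section~4]{KMP} on the curvature measures of $\B_p^n(a)$. They replace the constraint $\sum_k|a_kx_k|^p\le1$ by an exponential weight, and a Euclidean quantity coupling the coordinates by a Gaussian weight. All integrals then split into one-dimensional factors, and curvature can be evaluated at a typical boundary point, whose coordinates are asymptotically independent. We use the exponential weight (Lemma~\ref{lem:level}), though not the resulting formulas for intrinsic volumes. It lets us work with typical curvature where the classical methods need a bound on the largest curvature. We combine it with Blichfeldt's principle of enlarging the bodies while controlling their overlaps. Our construction develops the channel-filling idea of~\cite{BK}.

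The results fall into two groups. Section~\ref{sec:sup} concerns the supremum over all weights, and Section~\ref{sec:comp} concerns comparable weights. The proofs are given in Sections~\ref{sec:lower} and~\ref{sec:upper}.

\section{Main results on arbitrary weights}\label{sec:sup}

\subsection{Lower bounds}
We start with a construction that works for every convex body.

\begin{theorem}[Dense packings of affine images]\label{thm:lower}
Let $K\subset\R^n$ be a convex body, $n\ge2$. Let $K'$ be its orthogonal projection onto $\R^{n-1}=e_n^\perp$, and let $\ell$ be the length of its longest chord parallel to $e_n$. Put $D_q:=\diag(q,q^2,\dots,q^n)$. Then
\[
\liminf_{q\downarrow0}\delta(D_qK)\ge\frac{\Vol_n(K)}{\ell\,\Vol_{n-1}(K')}\ge\frac1n.
\]
In particular, for fixed $1\le p<\infty$ and $n\to\infty$,
\begin{equation}\label{eq:lower}
\Delta_p(n)\ge\frac{\Gamma(1+\frac1p)\,\Gamma(1+\frac{n-1}p)}{\Gamma(1+\frac np)}\sim\Gamma\Bigl(1+\frac1p\Bigr)\Bigl(\frac pn\Bigr)^{1/p}.
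\end{equation}
\end{theorem}

\begin{example}[$p=2$: ellipsoids]
Here~\eqref{eq:lower} reads
\[
\Delta_2(n)\ge\int_0^{\pi/2}\cos^nu\,du\sim\sqrt{\frac\pi{2n}}.
\]
This gives $\Delta_2(8)\ge35\pi/256>0.429$ and $\Delta_2(24)>0.253$. The optimal ball packings in these dimensions have densities $0.2536\ldots$ and $0.0019\ldots$; see~\cite{Vi,CKMRV}.
\end{example}

\subsection{Upper bounds}
Our main theorem says that the exponent in~\eqref{eq:lower} is the true one.

\begin{theorem}[Order of the maximal density]\label{thm:main}
For every $1<p<\infty$ there is a constant $C_p$ such that, for all $n\ge2$ and all $a\in(0,\infty)^n$,
\[
\delta\bigl(\B_p^n(a)\bigr)\le C_p\,(\log n)^{3/2}\,n^{-1/p}.
\]
Consequently, $\Delta_p(n)=n^{-1/p+o(1)}$ as $n\to\infty$.
\end{theorem}

This carries no information in small dimensions. For ellipsoids, they are covered by the next result.

\begin{theorem}[A uniform bound for ellipsoids]\label{thm:uniform}
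Every ellipsoid $E\subset\R^n$, $n\ge2$, satisfies $\delta(E)\le1-10^{-30}$.
\end{theorem}

The constant is certainly far from optimal. What matters is that it does not deteriorate when $E$ degenerates.

\subsection{A conjecture}
Our bounds for $\Delta_p(n)$ differ by a factor of order $(\log n)^{3/2}$, which we have not been able to remove. The proof of Theorem~\ref{thm:main} also does not apply to $p=1$.

\begin{conjecture}[Optimality of the construction]
For every $1\le p<\infty$, the sequence $n^{1/p}\Delta_p(n)$ is bounded.
\end{conjecture}

\section{Main results on comparable weights}\label{sec:comp}

The bodies in Theorem~\ref{thm:lower} have a single very short axis. Having many short axes forces an exponential loss. We count them by
\[
N(a):=\frac{a_1^2+\dots+a_n^2}{\max_ka_k^2}\in[1,n].
\]

\begin{theorem}[Exponential bound]\label{thm:exp}
There are absolute constants $c,C>0$ such that, for all $2\le p<\infty$, all $n$ and all $a\in(0,\infty)^n$,
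\[
\delta\bigl(\B_p^n(a)\bigr)\le Ce^{-cN(a)/p}.
\]
\end{theorem}

\begin{corollary}[Standard $\ell_p$-balls]\label{cor:exp}
There are absolute constants $c,C>0$ such that $\delta(\B_p^n)\le Ce^{-cn/p}$ for all $n$ and $1\le p<\infty$. For a sequence $p(n)\in[1,\infty)$, one has $\delta(\B_{p(n)}^n)\to0$ if and only if $p(n)=o(n)$.
\end{corollary}

\begin{remark}[On the dependence on $p$]
The exponent is optimal up to a factor of order $\log\log p$, by the following standard construction; compare~\cite{EOR}. Let $n\ge p\ge3$. At most $e^{n/p}(\sum_{k\in\mathbb Z}p^{-|k|^p})^n\le e^{Cn/p}$ integer vectors $d$ satisfy $\sum_k|d_k|^p<n/(p\log p)$. Centering balls at a maximal subset of $\mathbb Z^n$ with no such nonzero difference gives $\delta(\B_p^n)\ge\exp(-\frac np(\log\log p+C))$.
\end{remark}

\section{Proofs: The construction}\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower}. The point is that $D_qK$ can be tilted so as to cast nearly homothetic shadows of many different sizes.

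\medskip
\noindent\textit{Step 1: Shadows.}
Fix $\tau\in(0,1)$ and define the unit vector $w$ by
\[
w_k:=\tau^{k-1}\sqrt{1-\tau^2}\quad(k<n),\qquad w_n:=\tau^{n-1},
\]
so that $\sum_{l\ge k}w_l^2=\tau^{2(k-1)}$. Let $P$ be the orthogonal projection onto $w^\perp$. Gram--Schmidt orthonormalization of $Pe_1,\dots,Pe_{n-1}$ gives a basis $f_1,\dots,f_{n-1}$ of $w^\perp$. The numbers $r_{lk}:=\langle Pe_k,f_l\rangle$ satisfy $|r_{lk}|\le1$ and vanish for $k<l$. Moreover, for $k<n$,
\[
r_{kk}=\dist\bigl(e_k,\operatorname{span}\{w,e_1,\dots,e_{k-1}\}\bigr)=\Bigl(1-\frac{w_k^2}{\sum_{l\ge k}w_l^2}\Bigr)^{1/2}=\tau.
\]
Hence, uniformly in $x\in K$,
\[
q^{-l}\langle D_qx,f_l\rangle=\tau x_l+\sum_{k>l}r_{lk}q^{k-l}x_k\longrightarrow\tau x_l,\qquad q\downarrow0.
\]
Let $O_\tau$ be the rotation that maps each $f_l$ to $e_l$ and $w$ to $\pm e_n$, and put $D_q':=\diag(q,\dots,q^{n-1})$. We have shown that the projection of $O_\tau D_qK$ onto $\R^{n-1}$ equals $D_q'S_{q,\tau}$, where $S_{q,\tau}\to\tau K'$ in the Hausdorff metric.

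\medskip
\noindent\textit{Step 2: Columns.}
The longest chord of $D_qK$ parallel to $w$ has length
\[
\ell_{q,\tau}=\max\{s:\ sD_q^{-1}w\in K-K\}.
\]
Since $q^nD_q^{-1}w\to\tau^{n-1}e_n$, we have $\ell_{q,\tau}\sim q^n\tau^{1-n}\ell$. The translates of $O_\tau D_qK$ by integer multiples of $\ell_{q,\tau}e_n$ have disjoint interiors. They occupy the following fraction of the infinite cylinder over their shadow:
\[
\frac{q^{n(n+1)/2}\Vol_n(K)}{\ell_{q,\tau}\,q^{n(n-1)/2}\Vol_{n-1}(S_{q,\tau})}\longrightarrow\vartheta:=\frac{\Vol_n(K)}{\ell\,\Vol_{n-1}(K')}.
\]

\noindent\textit{Step 3: Filling the base.}
Fix $\eps>0$. By Vitali's covering theorem, the open cube $(0,1)^{n-1}$ contains finitely many disjoint sets $c_s+\tau_sK'$, with $\tau_s\in(0,1)$, of total volume greater than $1-\eps$. They are compact, so for small $q$ the sets $c_s+S_{q,\tau_s}$ are also disjoint subsets of the open cube. Place a column as in Step~2 over each of the sets
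\[
D_q'(k+c_s+S_{q,\tau_s}),\qquad k\in\mathbb Z^{n-1}.
\]
This is a packing by congruent copies of $D_qK$. As $q\downarrow0$, its density tends to a limit exceeding $(1-\eps)\vartheta$, which proves the first inequality.

The bound $\vartheta\ge1/n$ is the inequality of Rogers and Shephard~\cite{RS} for a chord and the complementary projection. For $K=\B_p^n$ we have $\ell=2$, $K'=\B_p^{n-1}$ and $D_qK=\B_p^n(q^{-1},\dots,q^{-n})$. The formula $\Vol_n(\B_p^n)=(2\Gamma(1+\frac1p))^n/\Gamma(1+\frac np)$ gives~\eqref{eq:lower}. \hfill$\Box$

\section{Proofs: Upper bounds}\label{sec:upper}

\subsection{Setup}
Since $\delta$ is invariant under scaling and isometries, we assume $a_n=\max_ka_k=1$. Put
\[
\varphi(u):=|u|^p,\qquad F(x):=\sum_{k=1}^n\varphi(a_kx_k),\qquad K_T:=\{F\le T\}.
\]
All bodies $K_T$, $T>0$, have the same packing density, so we are free to choose $T$. Let $\xi_1,\dots,\xi_n$ have the density
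\[
f_p(u):=\frac{e^{-|u|^p}}{2\Gamma(1+\frac1p)},
\]
let $W$ be standard exponential, and let $Z$ be a standard Gaussian vector in $\R^n$, all independent. Put $Y:=(\xi_k/a_k)_{k\le n}$ and $S:=F(Y)+W$. The next lemma is a form of the well-known representation in~\cite{BGMN}.

\begin{lemma}[Choice of the level]\label{lem:level}
If $\mathcal A$ is a Borel set with $\P[(Y,S)\in\mathcal A]\ge\alpha$, then for some $T\in[\frac n{2p},\frac{2n}p]$,
\[
\Vol_n\{y\in K_T:(y,T)\in\mathcal A\}\ge\Bigl(\alpha-\frac{12p}n\Bigr)\Vol_n(K_T).
\]
\end{lemma}

\begin{proof}
We may assume $\nu:=n/p\ge1$. The density of $(Y,S)$ at $(y,T)$ is proportional to $e^{-T}\mathbf 1_{K_T}(y)$. Thus, given $S=T$, the point $Y$ is uniform in $K_T$, and $S$ has the gamma distribution with parameter $\nu+1$. Since $\E(S-\nu)^2=\nu+2$, we have $\P[|S-\nu|>\nu/2]\le12/\nu$. The claim follows by conditioning on $S$.
\end{proof}

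\subsection{Thin lenses}
In this subsection and the next, $1<p<\infty$ is fixed, and all constants depend only on $p$. Since $F(x)^{1/p}\le\sum_k|a_kx_k|\le|a|\,|x|$, the body $K_T$ contains the centered ball of radius
\[
r:=T^{1/p}/|a|.
\]
We show that if two copies of $K_T$ overlap only slightly, then nearly all of their intersection lies very close to its boundary.

\begin{lemma}[Thin lenses]\label{lem:lens}
There is $c_1>0$ with the following property. Let $1<T\le2n/p$ and $0<h\le c_1r/\log n$. Let $g,g'$ be isometries such that, for some unit vector $w$ and some $b\in\R$,
\[
gK_T\subseteq\{\langle w,\cdot\rangle\le b\},\qquad g'K_T\subseteq\{\langle w,\cdot\rangle\ge b-2h\}.
\]
Then
\[
\Vol_n(gK_{T-1}\cap g'K_{T-1})\le\frac1n\Vol_n(gK_T\cap g'K_T).
\]
\end{lemma}

\begin{proof}
Let $x,x_0\in gK_{T-1}\cap g'K_{T-1}$ and $\theta:=2(\log n)/n\le1$. We claim that $x+\theta(x-x_0)\in gK_T$. The assumptions are symmetric in the two bodies, so the same then holds for $g'K_T$. Since $(1+\theta)^n\ge n$, the lemma follows by dilating about $x_0$.

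To prove the claim, take $g$ to be the identity. Let $y$ maximize $\langle w,\cdot\rangle$ on $K_T$. Then $\nabla F(y)=\kappa w$, where $\kappa\langle w,y\rangle=pT$ and $\langle w,y\rangle\ge r$. Put $u:=x-y$, $u_0:=x_0-y$ and $\eta:=2hpT/r$. Both $\langle\nabla F(y),u\rangle$ and $\langle\nabla F(y),u_0\rangle$ lie in $[-\eta,0]$. The function
\[
D(v):=F(y+v)-T-\langle\nabla F(y),v\rangle
\]
is convex and nonnegative. Hence
\[
D(u)\le\eta,\qquad D(u_0)\le\eta,\qquad F(x)\ge T-\eta.
\]

For real $s$ and $t\ne0$, the ratio
\[
\frac{\varphi(s+t)-\varphi(s)-\varphi'(s)t}{t^2(|s|+|t|)^{p-2}}
\]
is positive, continuous and homogeneous of degree $0$, and it has a finite positive limit as $t/s\to0$. So it lies between two positive constants. Summing over the coordinates gives $D(4v)\le CD(v)$ and $D(-2v)\le CD(v)$ for all $v$. Therefore,
\[
D(2u-u_0)\le\tfrac12D(4u)+\tfrac12D(-2u_0)\le C\eta,
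\]
and $F(2x-x_0)\le T+(C+1)\eta$. By convexity,
\[
F\bigl(x+\theta(x-x_0)\bigr)\le F(x)+\theta\bigl(F(2x-x_0)-F(x)\bigr)\le T-1+(C+2)\theta\eta.
\]
Since $\theta\eta\le8c_1$, the right-hand side is at most $T$ if $c_1$ is small.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We may assume that $n$ is large. Let
\[
M:=c_2\,n^{1/p}(\log n)^{-3/2}\in(1,n),
\]
where the small constant $c_2$ is fixed in Step~3. No other constant depends on $c_2$. We shall give a typical point of a body a Gaussian displacement so large that it rarely stays in that body, and show that it hardly ever lands in another one.

\medskip
\noindent\textit{Step 1: The probability of staying.}
By independence, for $\sigma>0$,
\[
\P[F(Y+\sigma Z)\le S]\le\E\,e^{(W+F(Y)-F(Y+\sigma Z))/2}=2\prod_{k=1}^n\beta(\sigma a_k),
\]
where
\[
\beta(s):=\E\int_\R\sqrt{f_p(u)f_p(u+sZ_1)}\,du=\int_\R e^{-s^2\omega^2/2}\psi(\omega)\,d\omega.
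\]
Here $\psi$ is the squared modulus of the unitary Fourier transform of $\sqrt{f_p}$, so it is a bounded probability density. Thus $\beta(s)<1$ for $s>0$, $\beta(s)\le C/s$, and $1-\beta(s)\ge cs^2$ for $s\le1$. It follows that $\beta(s)^{-2}\ge1+c_0s^2$ for some $c_0>0$ and all $s>0$. Define $\sigma$ by
\[
\prod_{k=1}^n(1+c_0\sigma^2a_k^2)=M^2.
\]
Then
\begin{equation}\label{eq:sigma}
\P[F(Y+\sigma Z)\le S]\le\frac2M,\qquad\sigma|a|\le CM,\qquad\sum_{k=1}^n\min\{1,\sigma^2a_k^2\}\le C\log n.
\end{equation}

\medskip
\noindent\textit{Step 2: The displaced point stays close.}
Consider the diffusions
\[
d\xi_k(u)=dB_k(u)-\tfrac12\varphi'(\xi_k(u))\,du,\qquad\xi_k(0)=\xi_k,
\]
driven by independent Brownian motions that are independent of $Y$. They are stationary and reversible; see~\cite[Section~1.11]{BGL}. Put $s_k:=\sigma a_k$, realize $Z$ as $Z_k=B_k(s_k^2)/s_k$, and let $Y_k':=\xi_k(s_k^2)/a_k$. The pair $(Y,Y')$ is exchangeable, so $\P[F(Y')\le F(Y)]\ge1/2$. Moreover,
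\[
a_k(Y_k+\sigma Z_k-Y_k')=\xi_k(0)+B_k(s_k^2)-\xi_k(s_k^2)=\frac12\int_0^{s_k^2}\varphi'(\xi_k(u))\,du.
\]
The last expression has $L^2$-norm at most $Cs_k^2$, and the middle one has $L^2$-norm at most $s_k+C$. By~\eqref{eq:sigma},
\[
\E|Y+\sigma Z-Y'|^2\le C\sigma^2\sum_{k=1}^n\min\{1,s_k^2\}\le C\sigma^2\log n.
\]
Hence, with $h_0:=C\sigma\sqrt{\log n}$ for a suitable $C$, we have $\dist(Y+\sigma Z,K_{F(Y)})\le h_0$ with probability at least $1/4$. So the set
\[
A_0:=\bigl\{y:\ \P[\dist(y+\sigma Z,K_{F(y)})\le h_0]\ge1/8\bigr\}
\]
satisfies $\P[Y\in A_0]\ge1/8$.

By the Gaussian isoperimetric inequality, a $1$-Lipschitz function of $Z$ that is at most $d$ with probability at least $1/8$ exceeds $d+2+u$ with probability at most $e^{-u^2/2}$, $u\ge0$. With $h:=h_0+\sigma(2+\sqrt{2\log n})$, this yields
\begin{equation}\label{eq:close}
\P[\dist(y+\sigma Z,K_{F(y)})>h]\le1/n,\qquad y\in A_0.
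\end{equation}

\medskip
\noindent\textit{Step 3: The set of typical points.}
The event $\{Y\in A_0,\ W\ge1\}$ has probability at least $1/(8e)$. By~\eqref{eq:sigma} and Markov's inequality, $\P[Y+\sigma Z\in K_S\mid Y,S]\le200/M$ outside an event of probability $1/100$. Lemma~\ref{lem:level} and~\eqref{eq:close} now give $T\in[\frac n{2p},\frac{2n}p]$ and a Borel set $A\subseteq K_{T-1}$ with $\Vol_n(A)\ge\Vol_n(K_T)/50$ such that
\begin{equation}\label{eq:good}
\P[y+\sigma Z\in K_T]\le\frac{200}M,\qquad\P[\dist(y+\sigma Z,K_T)>h]\le\frac1n,\qquad y\in A.
\end{equation}
By~\eqref{eq:sigma}, $h/r\le CMn^{-1/p}\sqrt{\log n}=Cc_2/\log n$. We choose $c_2$ so small that Lemma~\ref{lem:lens} applies.

\medskip
\noindent\textit{Step 4: Counting pairs.}
Consider a packing by copies of $K:=K_T$. Let $K_i=g_iK$, $i\le\mathcal N_R$, be its members inside $R\B_2^n$. The sets $A_i:=g_iA$ are disjoint; let $f$ be the indicator function of their union. Denote the density of $\sigma Z$ by $k_\sigma$. The Cauchy--Schwarz inequality on the ball of radius $R+\sqrt R$ gives, as $R\to\infty$,
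\begin{equation}\label{eq:CS}
J:=\sum_{i,j}\int_{A_i}\int_{A_j}k_\sigma(y-x)\,dy\,dx=\int_{\R^n}(f*k_{\sigma/\sqrt2})^2\ge(1-o(1))\frac{\mathcal N_R^2\Vol_n(A)^2}{\Vol_n(R\B_2^n)}.
\end{equation}

We bound $J$ from above, in units of $\mathcal N_R\Vol_n(K)$. By~\eqref{eq:good}, the terms with $i=j$ contribute at most $200/M$. Since $f\le1$, the pairs $(x,y)\in A_i\times A_j$ with $\dist(y,K_i)>h$ contribute at most $1/n$. By symmetry, so do the pairs with $\dist(x,K_j)>h$.

It remains to treat $i\ne j$ when both distances are at most $h$. Choose a unit vector $w=w_{ij}$ and a number $b$ with $K_i\subseteq\{\langle w,\cdot\rangle\le b\}$ and $K_j\subseteq\{\langle w,\cdot\rangle\ge b\}$. The vector $z:=y-x$ then satisfies
\[
\langle w,z\rangle=(\langle w,y\rangle-b)+(b-\langle w,x\rangle)\le2h.
\]
For each such $z$, Lemma~\ref{lem:lens} applies to $K_i$ and $K_j-z$, and gives
\[
\Vol_n\bigl(A_i\cap(A_j-z)\bigr)\le\frac1n\Vol_n\bigl(K_i\cap(K_j-z)\bigr).
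\]
For fixed $i$ and $z$, the sum of the right-hand sides over all $j$ is at most $\Vol_n(K)/n$. Integrating against $k_\sigma(z)\,dz$, we see that the remaining pairs contribute at most $1/n$.

Comparison with~\eqref{eq:CS} shows that the density of the packing is at most $50^2(200/M+3/n)$. This is the asserted bound. The last statement of the theorem follows by combining it with~\eqref{eq:lower}. \hfill$\Box$

\subsection{Proof of Theorem~\ref{thm:uniform}}
For $n=2$ we have $\delta(E)=\pi/\sqrt{12}$ by~\cite{FT}. Let $n\ge3$ and $p=2$, and write
\[
\|x\|:=\sqrt{F(x)},\qquad t:=\frac{n-1}2,\qquad E:=K_t,\qquad\mathbf n(x):=(a_k^2x_k)_{k\le n}.
\]
Then $|\mathbf n(x)|\le\|x\|\le|x|$ and $\|x+v\|^2\le\|x\|^2-|\mathbf n(x)|^2+|v+\mathbf n(x)|^2$. Consequently, whenever
\[
\rho(x)^2:=t-\|x\|^2+|\mathbf n(x)|^2
\]
is positive, $E$ contains the Euclidean ball with center $x-\mathbf n(x)$ and radius $\rho(x)$. Fix
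\[
\tau:=10^{-10},\qquad h:=10^{-29},\qquad\lambda:=10^{15/2},\qquad\text{so that}\quad\lambda^2h=10^{-4}\tau.
\]

\medskip
\noindent\textit{Step 1: Two enlargements.}
For $x'$ in the projection of $E$ onto $\R^{n-1}$, put $\theta(x'):=(t-\|(x',0)\|^2)^{1/2}$, and define
\[
G:=\{(x',x_n):\ \theta(x')\ge\tau,\ |x_n|\le\theta(x')+h\}.
\]
Every $x\in G$ satisfies $\dist(x,E)\le h$ and $\rho(x)\ge\theta(x')\ge\tau$. If $x'$ is uniform in the projection, then $\P[\theta^2>u]=(1-u/t)^t\in[1-u,e^{-u}]$ for $0\le u\le t$. Hence $\E\theta\le1$ and $\P[\theta<\tau]\le\tau^2$, so that
\begin{equation}\label{eq:G}
\frac{\Vol_n(G)}{\Vol_n(E)}\ge1+\frac{h(1-\tau^2)-\tau^3}{\E\theta}\ge1+8\cdot10^{-30}.
\end{equation}

Let $E^+$ be the set of points at distance at most $1.1\tau/4$ from the center of some ball of radius $\tau/4$ contained in $E$. For a packing $E_i=g_iE$, write $G_i:=g_iG$ and $E_i^+:=g_iE^+$. As in~\cite{Bl,FK}, no point lies in three of the sets $E_i^+$. Indeed, three vectors of length at most $1.1$ satisfy $\sum_{i<j}|c_i-c_j|^2\le9\cdot1.21<12$, so they cannot be the centers of nonoverlapping unit balls.

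\medskip
\noindent\textit{Step 2: The location of an overlap.}
Suppose that $\Omega:=G_i\cap G_j\ne\varnothing$ for some $i\ne j$, and use coordinates in which $E_i=E$. Let $w$ be the unit normal of a hyperplane separating $E$ from $E_j$, pointing toward $E_j$. Let $y_*$ maximize $\langle w,\cdot\rangle$ on $E$. Then $\mathbf n(y_*)=\varrho w$ with $\varrho>0$, and
\begin{equation}\label{eq:expand}
\|x\|^2-t=2\varrho\langle w,x-y_*\rangle+\|x-y_*\|^2,\qquad x\in\R^n.
\end{equation}
A point $x\in\Omega$ is within distance $h$ of both bodies, so $|\langle w,x-y_*\rangle|\le h$. Its nearest point $y$ in $E$ satisfies $\langle w,y_*-y\rangle\le2h$, whence $\|y-y_*\|^2\le4\varrho h$ by~\eqref{eq:expand}. Thus $\|x-y_*\|\le2\sqrt{\varrho h}+h$. Using $|\mathbf n(x)|\le\varrho+\|x-y_*\|$ and~\eqref{eq:expand} again, we get
\[
\tau^2\le\rho(x)^2\le\varrho^2+2\varrho\|x-y_*\|+2\varrho h\le\bigl(\varrho+2\sqrt{\varrho h}\bigr)^2.
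\]
As $h\le\tau/8$, this forces $\varrho\ge\tau/2$. In particular, $\|x-y_*\|\le3\sqrt{\varrho h}$ for all $x\in\Omega$.

\medskip
\noindent\textit{Step 3: Expanding the overlap.}
Fix $x_0\in\Omega$. The affine map
\[
x\mapsto x^*:=x_0+\lambda(x-x_0)+(\lambda^2-\lambda)\langle w,x-x_0\rangle w
\]
has determinant $\lambda^{n+1}$. For $x\in\Omega$, Step~2 gives $\langle w,x^*-y_*\rangle\le3\lambda^2h$ and
\[
\|x^*-y_*\|\le9\lambda\sqrt{\varrho h}+2\lambda^2h\le10\lambda\sqrt{\varrho h}\le\varrho/4.
\]
Therefore $|\mathbf n(x^*)|\ge3\varrho/4$, and $\|x^*\|^2-t\le106\lambda^2h\varrho$ by~\eqref{eq:expand}. Since $\sqrt{u^2-d}\ge u-d/u$ for $0\le d\le u^2$, it follows that
\[
\rho(x^*)\ge|\mathbf n(x^*)|-142\lambda^2h\ge|\mathbf n(x^*)|-\frac\tau{40}\ge\frac\tau4.
\]
So $E$ contains a ball of radius at least $\tau/4$ within distance $\tau/40$ of $x^*$, which implies $x^*\in E_i^+$. The map is unchanged when $w$ is replaced by $-w$, so also $x^*\in E_j^+$. Hence
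\[
\Vol_n(G_i\cap G_j)\le\lambda^{-4}\Vol_n(E_i^+\cap E_j^+).
\]

\medskip
\noindent\textit{Step 4: Conclusion.}
By Step~1, the sets $E_i^+\cap E_j^+$, $i<j$, are disjoint. Summing over the bodies inside $R\B_2^n$, we obtain
\[
\mathcal N_R\Vol_n(G)\le\Vol_n\Bigl(\bigcup_iG_i\Bigr)+\sum_{i<j}\Vol_n(G_i\cap G_j)\le(1+10^{-30})\Vol_n\bigl((R+1)\B_2^n\bigr).
\]
Together with~\eqref{eq:G}, this proves the theorem. \hfill$\Box$

\subsection{Proof of Theorem~\ref{thm:exp}}
Put $m:=N(a)/p\le n/p$. We may assume that $m$ exceeds a large absolute constant. Define the absolute constants
\[
\Lambda:=8\cdot36^2,\quad C_1:=\tfrac32\,\E\bigl[(1+|Z_1|)^2e^{2+2|Z_1|}\bigr],\quad L:=16C_1\Lambda,\quad s:=L^{-1/2},\quad\eps:=s^2/\Lambda.
\]
Let $\sigma:=s/p$ and $\mu:=36\eps/p^2$, and denote the law of $\sigma Z$ by $\gamma$.

\medskip
\noindent\textit{Step 1: Splitting the curvature.}
Let $\chi$ be a convex $C^1$-function with $\chi''(u)=\varphi''(u)\mathbf 1\{|u|^p>L\}$. Then $(\varphi-\chi)''\le p^2L$ and $\chi''(u)\le p^2|u|^{2p-2}/L$. By Taylor's formula,
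\begin{equation}\label{eq:taylor}
F(y+x)\le F(y)+\langle\nabla F(y),x\rangle+R_y(x)+\tfrac12p^2L|x|^2,
\end{equation}
where
\[
R_y(x):=\sum_{k=1}^n\bigl(\chi(a_ky_k+a_kx_k)-\chi(a_ky_k)-\chi'(a_ky_k)a_kx_k\bigr)
\]
is nonnegative and convex in $x$.

\medskip
\noindent\textit{Step 2: The set of typical points.}
Define $v(y)\in\R^n$ by $v_k(y):=a_k\varphi'(a_ky_k)\mathbf 1\{|a_ky_k|\le1\}$. Then $|v_k|\le p$ and $\langle\nabla F(y),v(y)\rangle=|v(y)|^2$. Since $0.88\le\Gamma(1+\frac1p)\le1$,
\[
\E|v(Y)|^2=\frac{N(a)\,p^2}{\Gamma(1+\frac1p)}\int_0^1u^{2p-2}e^{-u^p}\,du\in\bigl[\tfrac16p^2m,\ p^2m\bigr].
\]
The variance of $|v(Y)|^2$ is at most $p^2\,\E|v(Y)|^2\le p^4m$.

Next, put $b_k:=1+|Z_k|$. As $36\eps\le s$, we have $|\sigma Z_k-\mu v_k|\le sb_k/p$. The bound on $\chi''$ gives
\[
R_Y\bigl(\sigma Z-\mu v(Y)\bigr)\le\frac{s^2}{2L}\sum_{k=1}^na_k^2b_k^2\bigl(|\xi_k|+b_k/p\bigr)^{2p-2}.
\]
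For $b>0$, splitting the integral at $1$ shows that
\[
\E\bigl(|\xi_1|+b/p\bigr)^{2p-2}\le\frac{e^{2b}}{0.88}\Bigl(\frac1{2p-1}+\frac{\Gamma(2-\frac1p)}p\Bigr)\le\frac{3e^{2b}}p.
\]
Thus $\E R_Y(\sigma Z-\mu v(Y))\le C_1s^2m/L=\eps m/16$. Let $G_0$ be the set of all $y$ with
\begin{equation}\label{eq:G0}
\tfrac1{12}p^2m\le|v(y)|^2\le2p^2m,\qquad\E R_y\bigl(\sigma Z-\mu v(y)\bigr)\le\eps m/4.
\end{equation}
The inequalities of Chebyshev and Markov give $\P[Y\in G_0]\ge\frac34-\frac{144}m$. By Lemma~\ref{lem:level}, there is $T\in[\frac n{2p},\frac{2n}p]$ such that $G:=G_0\cap K_T$ has volume at least $\frac12\Vol_n(K_T)$. For $K:=K_{T-\eps m}$ we obtain
\begin{equation}\label{eq:gain}
\frac{\Vol_n(G)}{\Vol_n(K)}\ge\frac12\Bigl(1-\frac{\eps m}T\Bigr)^{-n/p}\ge\frac12e^{\eps m/2}.
\end{equation}

\medskip
\noindent\textit{Step 3: A large convex set at each typical point.}
For $y\in G$, consider the closed convex set
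\[
H_y:=\{x:\ \langle\nabla F(y),x\rangle+R_y(x)\le-2\eps m\}.
\]
Let $X:=\sigma Z-\mu v(y)$. By~\eqref{eq:G0}, we have $\langle\nabla F(y),X\rangle\le-3\eps m$ with probability at least $1/2$, and $R_y(X)\le\eps m$ with probability at least $3/4$. So $\P[X\in H_y]\ge1/4$. The Cauchy--Schwarz inequality, applied to the density of $X$ with respect to $\gamma$, yields
\[
\gamma(H_y)\ge\tfrac1{16}e^{-\mu^2|v(y)|^2/\sigma^2}\ge\tfrac1{16}e^{-\eps m/4}=:q.
\]

\medskip
\noindent\textit{Step 4: Bounding the multiplicity.}
Let $(g_iK)$ be a packing, and suppose that a point $z$ belongs to $g_iG$ for $i=1,\dots,M$. Let $H_i$ be the image of $H_{g_i^{-1}z}$ under the linear part of $g_i$, so that $\gamma(H_i)\ge q$. If $x\in H_i$ and $\frac12p^2L|x|^2<\eps m$, then $z+x$ is an interior point of $g_iK$ by~\eqref{eq:taylor}. Hence, for $i\ne j$, the convex set $H_i\cap H_j$ has distance at least $d:=(2\eps m/(p^2L))^{1/2}$ from the origin. It lies in a half-space at that distance, so
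\[
\gamma(H_i\cap H_j)\le e^{-d^2/(2\sigma^2)}=e^{-\eps m}\le q^2/2.
\]
Put $\Sigma:=\sum_i\gamma(H_i)\ge Mq$. Then
\[
\Sigma^2\le\int\Bigl(\sum_i\mathbf 1_{H_i}\Bigr)^2d\gamma\le\Sigma+\frac{M^2q^2}2\le\Sigma+\frac{\Sigma^2}2.
\]
Thus $\Sigma\le2$ and $M\le32e^{\eps m/4}$. Since $G$ is bounded, the density of the packing is at most $32e^{\eps m/4}\Vol_n(K)/\Vol_n(G)$. By~\eqref{eq:gain}, this is at most $64e^{-\eps m/4}$. \hfill$\Box$

\subsection{Proof of Corollary~\ref{cor:exp}}
For $p\ge2$, apply Theorem~\ref{thm:exp} with $N(a)=n$. For $1\le p\le2$, the classical argument with inscribed balls suffices (see~\cite{FFV}). Indeed, $\sqrt n\,\B_2^n\subseteq n^{1/p}\B_p^n\subseteq n\B_1^n$, so Blichfeldt's bound and Stirling's formula give
\[
\delta(\B_p^n)\le\frac{n+2}2\,2^{-n/2}\,\frac{\Vol_n(n\B_1^n)}{\Vol_n(\sqrt n\,\B_2^n)}=\bigl(\sqrt{e/\pi}+o(1)\bigr)^n.
\]
In the other direction, the tiling by cubes shows that
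\[
\delta(\B_p^n)\ge2^{-n}\Vol_n(\B_p^n)\ge\frac{e^{-n/p}}{\Gamma(1+\frac np)}.
\]
This stays away from $0$ along every subsequence on which $n/p$ is bounded. \hfill$\Box$

\end{document}
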